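\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dlog}{d\log}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}

\theoremstyle{plain}
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}

\title{Smoothing algebraic cycles of codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper determines the dimensions in which algebraic cycles of
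codimension three can always be smoothed with rational coefficients.
Let $X$ be a non-singular complex projective variety of dimension $n$.
Call a class $z$ in the Chow group $\CH^c(X)$ \emph{smoothable} if
\[ z=\sum m_i\,[Z_i] \]
for integers $m_i$ and non-singular closed subvarieties $Z_i$ of $X$,
and \emph{rationally smoothable} if a non-zero multiple of $z$ is
smoothable. The question whether all cycles are smoothable goes back
to Borel and Haefliger \cite{BH}, who asked it for homology classes.

Write $d=n-c$. Hironaka \cite{Hi} gave a positive answer when
$d\le 3$ and $2d<n$, and Koll\'ar and Voisin \cite{KV} did so whenever
$2d<n$. Counterexamples were found by Hartshorne, Rees, and Thomas
\cite{HRT} on Grassmannians, by Debarre \cite{De} and Benoist and
Debarre \cite{BD} on Jacobians, and by Benoist and Voisin \cite{BV} in
the middle dimension. These examples rest on congruences, which
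disappear when the cycle is replaced by a multiple. With rational
coefficients the best general result has been that of Kleiman
\cite[\S5]{Kl}: the class $(c-1)!\,z$ is smoothable provided
\begin{equation}\label{eq:kleiman}
 n\le 2c+1 .
\end{equation}
We know of no published improvement of this range, and of no published
counterexample outside it.

For $c=3$, Kleiman's condition reads $n\le 7$. We will show that the
true bound is nine: \emph{all cycles of codimension three on all
non-singular projective varieties of dimension $n$ are rationally
smoothable if and only if $n\le 9$.}

The positive half follows Kleiman's method, with a different
degeneracy locus. His determinantal loci of codimension three acquire
singularities in codimension eight, while Pfaffian loci stay
non-singular up to codimension nine. This property of Pfaffians is
familiar from the construction of subvarieties of projective space
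\cite{Ok}, and the known formula for their classes \cite{JLP},
\cite{HT} shows that there are enough of them.

The negative half is the larger part of the paper. Following Mumford
\cite{Mu} and Bloch and Srinivas \cite{BS}, one attaches to a
two-parameter family of cycles of codimension three an infinitesimal
invariant $b\in H^3(X,\Omega^1_X)$. We prove that if the members of
the family are non-singular, and the determinant of the normal bundle
of the family is the pullback of a line bundle $L$ on $X$, then
\begin{equation}\label{eq:intro}
 c_1(L)\cdot b^3=0 \quad\text{in } H^{10}(X,\Omega^4_X).
\end{equation}
This says nothing when $n\le 9$. We apply a form of it to a resolution
of a quotient of a simple abelian tenfold, where the hypothesis on the
normal bundle is supplied by Sommese's Barth--Lefschetz theorem
\cite{So}. Hodge theory then turns the cubic equation into a linear
one, which passes to linear combinations and which some cycles
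violate.

In Section~\ref{sec:thm} we state the theorem, prove its positive
part, and describe the tenfold. The negative part is proved in
Section~\ref{sec:proof}. Section~\ref{sec:ten} contains a check on the
basic identity and the questions that remain.

\section{Pfaffian loci; the theorem and applications}\label{sec:thm}

\subsection{The Main Theorem}
All varieties are over $\C$.

\begin{main}
\textup{(a)} Let $X$ be a non-singular projective variety of dimension
$n\le 9$. Every class in $\CH^3(X)$ that is an integer polynomial in
Chern classes of vector bundles is smoothable. In particular $2z$ is
smoothable for every $z\in\CH^3(X)$.

\textup{(b)} For every $n\ge 10$ there is a non-singular projective
variety $X$ of dimension $n$ with an algebraically trivial class
$z\in\CH^3(X)$ that is not rationally smoothable.
\end{main}

\subsection{Pfaffian loci}
Let $\cE$ be a vector bundle of rank $2k+1\ge 3$ on $X$, and let $L$
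be a line bundle such that $\Lambda^2\cE\otimes L$ is generated by its
sections. A section is an alternating map $\cE^\vee\to\cE\otimes L$.
Among alternating matrices of size $2k+1$, those of rank at most
$2k-2$ form a variety of codimension $3$. It is non-singular outside
the matrices of rank at most $2k-4$, which have codimension $10$. By
generic smoothness, the locus $Y$ where a general section has rank at
most $2k-2$ is empty or of codimension $3$, and it is non-singular
outside a subset of codimension $10$ in $X$.

The class of $Y$ is the Schur polynomial $s_{21}=c_1c_2-c_3$ of the
formal bundle $\cE\otimes L^{1/2}$ (\cite{JLP}, \cite{HT}; the formula
holds in the Chow ring, since it does so in the universal case). With
$c_i=c_i(\cE)$ and $\ell=c_1(L)$, this is
\begin{equation}\label{eq:pf}
 [Y]=c_1c_2-c_3+(k\,c_1^2+c_2)\,\ell+k(k+1)\,c_1\ell^2
      +\tfrac16 k(k+1)(2k+1)\,\ell^3 .
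\end{equation}

\begin{proof}[Proof of part \textup{(a)}]
Products of three divisor classes are smoothable by Bertini's theorem.
Any vector bundle $\cE$ can be given odd rank at least $3$ by adding
trivial summands. Since $n\le 9$, the locus $Y$ is non-singular, and
\eqref{eq:pf} shows that $(c_1+\ell)c_2-c_3$ is smoothable whenever
$\Lambda^2\cE\otimes L$ is generated by sections. Every divisor class
$D$ is a difference of two such classes $\ell$. Hence $D\cdot c_2(\cE)$
is smoothable, and then so is $c_3(\cE)$. This accounts for all
monomials of degree three in Chern classes. Finally, a subvariety $W$
of codimension three has $c_3(\cO_W)=2[W]$ \cite[Ex.~15.3.1]{Fu}, and
$\cO_W$ has a finite resolution by vector bundles.
\end{proof}

For $c\ge 4$ and $n\le 9$, condition \eqref{eq:kleiman} holds, and
divisors are always smoothable. This gives the first corollary.

\begin{cor}
On a non-singular projective variety of dimension at most $9$, every
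cycle of codimension different from two is rationally smoothable.
\end{cor}

The Chow ring of a Grassmannian is generated by Chern classes, and the
minimal classes on a Jacobian are, up to sign, Chern classes of Picard
bundles \cite{Ma}. So we also have the following statement, whose
analogue in codimension two is false \cite{HRT}, \cite{BD}.

\begin{cor}
All cycles of codimension three on the Grassmannian
$\operatorname{Gr}(3,6)$ are smoothable. On a Jacobian of dimension at
most $9$, the minimal cohomology class $\Theta^3/3!$ is an integer
combination of classes of non-singular subvarieties.
\end{cor}

\subsection{The tenfold}\label{ss:tenfold}
Let $G$ be the group of twelfth roots of unity, $K=\Q(G)$, and
$F=\Q(\sqrt3)\subset K$. Consider polarized abelian varieties of
dimension $10$ with an action of the integers of $K$, of signature
$(2,3)$ at both real places of $F$. With a level structure they form a
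family over a non-singular connected variety $\cS$ of dimension $12$
\cite{Sh}, defined over $\overline{\Q}$. Let $A$ be a very general
member. By this we mean that its moduli point lies on no proper
subvariety of $\cS$ defined over $\overline\Q$, and that its Hodge
group is the generic one. We have
\[ H^1(A,\C)=U_1\oplus U_1'\oplus U_2\oplus U_2', \]
where $\zeta\in G$ acts on the summands by $\zeta$, $\zeta^{-1}$,
$\zeta^5$, $\zeta^{-5}$. Each summand has dimension $5$, and its two
Hodge numbers are $2$ and $3$. The polarization is
$\theta=\theta_1+\theta_2$, where $\theta_i\in U_i\otimes U_i'$
identifies $U_i'$ with the dual of $U_i$.

We use two standard facts about this family. The Kodaira--Spencer map
identifies the tangent space of $\cS$ with
$\bigoplus_i\Hom(U_i^{1,0},U_i^{0,1})$. The complexified Hodge group
of $A$ lies in $\operatorname{GL}(U_1)\times\operatorname{GL}(U_2)$
and contains $\SL(U_1)\times\SL(U_2)$. The four summands are pairwise
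non-isomorphic irreducible representations of the last group, so
$\End(A)\otimes\Q=K$, and $A$ is simple.

Write $U_i\otimes U_i'=\End(U_i)=\C\theta_i\oplus T_i$, with $T_i$ the
traceless part. Then $H^1(A,\C)^G=0$ and
\[ H^2(A,\C)^G=\C\theta_1\oplus\C\theta_2\oplus T_1\oplus T_2 . \]
The classes $\theta_i$ and the subspaces $T_i$ are defined over $F$,
and the conjugation of $F$ exchanges the indices. Thus
$T_1\oplus T_2$ is the complexification of a rational Hodge structure
$T$.

The group $G$ acts freely on the complement $A^\circ$ of a finite set.
Let $X\to A/G$ be a projective resolution which is an isomorphism over
$X^\circ=A^\circ/G$, such that $E=X\smallsetminus X^\circ$ is a
divisor with non-singular components. We regard classes in $H^*(A)^G$
as classes on $X$ by pullback from $A/G$. Choose a birational morphism
$p:\widetilde A\to A$, with $\widetilde A$ non-singular and
projective, such that the quotient map induces a morphism
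$q:\widetilde A\to X$. Fix a divisor of class $\theta$, and for
$t\in\Pic^0(A)=\CH^1(A)_{\mathrm{alg}}$ set
\begin{equation}\label{eq:zt}
 z_t=q_*p^*(\theta\cdot t\cdot t)\in\CH^3(X).
\end{equation}
These classes are algebraically trivial. We will show that they are
not all rationally smoothable.

\section{Proof of the Theorem}\label{sec:proof}

\subsection{Families of non-singular subvarieties}
In this subsection $X$ is any non-singular projective variety. Let $B$
be a non-singular quasi-projective surface with \'etale coordinates
$t_1,t_2$ vanishing at a point $0$. For
$\alpha\in H^r(X\times B,\Omega^r)$ and $t\in B$, let
$\alpha^\natural(t)\in H^r(X,\Omega_X^{r-2})$ be the coefficient of
$dt_1\wedge dt_2$ in $\alpha$ along $X\times\{t\}$.

Let $\iota:\cZ\to X\times B$ be a closed subvariety of codimension
three that is smooth over $B$, with normal bundle $N$. Let $i:Z\to X$
be its fiber over $0$. Set
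\[ b(t)=[\cZ]^\natural(t)\in H^3(X,\Omega^1_X),\qquad
   b'(t)=\bigl(\iota_*c_1(N)\bigr)^\natural(t)\in H^4(X,\Omega^2_X). \]

\begin{lemma}\label{lem:identity}
There is a class $w\in H^6(Z,\cO_Z)$ such that
\[ b(0)^3=i_*(w)\qquad\text{and}\qquad
   3\,b(0)^2\,b'(0)=4\,i_*\bigl(w\cdot c_1(N)\bigr). \]
\end{lemma}

If $\det N$ is the pullback of $L$, then $b'=c_1(L)\,b$, and the lemma
gives \eqref{eq:intro}.

We use residue symbols in the proof. If a regular sequence
$y=(y_1,\dots,y_r)$ defines a non-singular subvariety $C$, we write
$\delta(y)$ for the section of the local cohomology sheaf
$\underline{H}^r_C(\cO)$ given by the fraction $1/(y_1\cdots y_r)$.
The class of $C$ is represented by
$\delta(y)\,dy_1\wedge\dots\wedge dy_r$. For locally free coefficients
one has $H^{r+j}_C=H^j(\underline{H}^r_C)$. Repeated indices will be
summed over $\{1,2\}$.

\begin{proof}
\emph{Step 1: the Hilbert scheme.}
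Let $\cH$ be the Hilbert scheme of subschemes $\xi\subset B$ of length
three. It is non-singular and irreducible of dimension $6$. The
product of the three forms $dt_1\wedge dt_2$ on $B^3$ descends to a
nowhere vanishing $6$-form $\omega$ on $\cH$ \cite{Be}. Let $M$ be the
scheme of pairs $(\xi,\gamma)$ with $\gamma:\xi\to X$ a morphism, and
let $M_\cZ\subset M$ be the subscheme where the graph of $\gamma$ lies
in $\cZ$. Both are smooth over $\cH$, and $M_\cZ$ has codimension $9$.
The norm along $\xi$ of $\det N$ is a line bundle $\Lambda$ on
$M_\cZ$.

The constant maps give a morphism $X\times\cH\to M$. Pull back by it
the class of $M_\cZ$ and the push-forward of $c_1(\Lambda)$, and take
the coefficients of $\omega$. We obtain regular functions on $\cH$
with values in $H^9(X,\Omega^3_X)$ and $H^{10}(X,\Omega^4_X)$. Over
triples of distinct points, $M_\cZ\subset M$ is
$\cZ^3\subset(X\times B)^3$. At $\xi=\{t,t',t''\}$ the two functions
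therefore have the values
\[ b(t)b(t')b(t'')\quad\text{and}\quad
   b'(t)b(t')b(t'')+b(t)b'(t')b(t'')+b(t)b(t')b'(t''). \]
Let $\xi_0$ be defined by the square of the maximal ideal
$\mathfrak m$ of $0$. By continuity, the values at $\xi_0$ are
$b(0)^3$ and $3\,b(0)^2b'(0)$. We now compute them in another way.

\emph{Step 2: jets.}
The first order neighborhood $\cH_1$ of $\xi_0$ has six coordinates
$c^{kl}_m=c^{lk}_m$. Over $\cH_1$ the universal subscheme is given by
$t_kt_l=c^{kl}_m t_m$, and its ideal contains $\mathfrak m^3$. Let $J$
be the variety of maps
$\gamma:\operatorname{Spec}(\cO_B/\mathfrak m^4)\to X$. Then
$X\times\cH_1\to M$ factors through $J\times\cH_1$, where $X\to J$ is
the section of constant maps. The two values at $\xi_0$ are thus
restrictions to $X$ of classes on $J$. Let $J_Z\subset J$ be the locus
where $\gamma(0)\in Z$. The section $X\to J$ meets $J_Z$ transversally
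in $Z$.

Let $f$ be a column of three local equations for $\cZ$. Expand
\[ f(\gamma(t),t)=f_0+u_jt_j+\tfrac12h_{kl}t_kt_l
   +\tfrac16 g_{jkl}t_jt_kt_l , \]
with $h$ and $g$ symmetric in their indices. The distinct entries of
$f_0,u,h,g$ are part of a system of \'etale coordinates on $J$, and
$J_Z$ is given by $f_0=0$. Let $C\subset J_Z$ be given by $u=0$. Set
$\Delta=\det(h_{11},h_{12},h_{22})$. Where $\Delta\ne0$, define six
functions $y^{kl}_m=y^{lk}_m$ and two functions $\eta^j$ by
\[ u_m=y^{kl}_mh_{kl},\qquad \eta^j=y^{jk}_k . \]
The function $\Delta$ is not a zero divisor on the local cohomology
sheaves along $C$, so identities in these sheaves may be checked where
$\Delta\ne0$. The symbol $\delta(y)$ is a constant multiple of
$\Delta^2\delta(u)$, and so it is regular.

The nine equations of $M_\cZ$ pull back on $J\times\cH_1$ to $f_0$ and
$(y^{kl}_m+\frac12c^{kl}_m)h_{kl}$. For $c=0$ they form a regular
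sequence defining $C$. Along $J\times\{\xi_0\}$ the class of $M_\cZ$
therefore pulls back to
\begin{equation}\label{eq:symbol}
 \delta(f_0)\,d^3f_0\wedge\delta(y)\,d^6(y+\tfrac12c).
\end{equation}
Let $\tilde f=mf$ be a second system of equations, with $m$ an
invertible matrix. Write $m_0+m_jt_j+\cdots$ and $a_0+a_jt_j+\cdots$
for the expansions of $m$ and $a=\det m$ along $(\gamma(t),t)$. On
$J_Z$ we have
\begin{equation}\label{eq:trans}
\begin{gathered}
 \tilde u_j=m_0u_j,\qquad \tilde h_{jk}=m_0h_{jk}+m_ju_k+m_ku_j,\\
 \tilde g_{jkl}\equiv m_0g_{jkl}+m_jh_{kl}+m_kh_{lj}+m_lh_{jk}\pmod u .
\end{gathered}
\end{equation}
Hence $\delta(\tilde y)=\delta(y)$, and these symbols define a class
$w_J\in H^6_C(J_Z,\cO)$. The coefficient of $\omega$ in
\eqref{eq:symbol} is the Gysin image of $\epsilon\,w_J$, for a
non-zero constant $\epsilon$. Let $w$ be the restriction of
$\epsilon\,w_J$ to $Z$. Then $b(0)^3=i_*(w)$.

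For the second value, we multiply \eqref{eq:symbol} by the cocycle
$\dlog\Nm(a)$. Over $\cH_1$, multiplication by $t_j$ on the universal
subscheme has trace $c^{jk}_k$, and multiplication by $t_kt_l$ has
trace zero. So along $c=0$
\[ \dlog\Nm(a)=3\,\dlog a_0+(a_j/a_0)\,dc^{jk}_k . \]
In a product with \eqref{eq:symbol} we may replace $dc$ by $-2\,dy$.
Thus $3\,b(0)^2b'(0)$ is obtained from the cocycle
\[ \epsilon\,\delta(y)\bigl(3\,\dlog a_0-2(a_j/a_0)\,d\eta^j\bigr), \]
with values in $\underline{H}^6_C(\Omega^1_{J_Z})$, by restricting its
class to $Z$ and applying $i_*$. The cocycle
$\epsilon\,\delta(y)\,\dlog a_0$ gives $i_*(w\cdot c_1(N))$ in the
same way. It remains to prove that
\begin{equation}\label{eq:cobound}
 \delta(y)\bigl(\dlog a_0+2(a_j/a_0)\,d\eta^j\bigr)
\end{equation}
is a coboundary.

\emph{Step 3: the coboundary.}
We work on $J_Z$. Define $\Gamma$ and $\Phi$, symmetric in their upper
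indices, by
\[ g_{jpq}=\Gamma_{jpq}^{rs}h_{rs},\qquad
   m_0^{-1}m_jh_{pq}=\Phi_{j,pq}^{rs}h_{rs}. \]
Let $V_j$ be the constant vector in the space of the variables $y$
with components
$(V_j)^{rs}_k=\frac12(\delta^r_j\delta^s_k+\delta^s_j\delta^r_k)$, and
let $V_j\delta(y)$ be the derivative of the symbol in this direction.
To the system $f$ we attach the sections
\begin{align*}
 \Psi_0&=\delta(y)\,\dlog\Delta, &
 \Psi_1&=V_j\delta(y)\,d\eta^j,\\
 \Psi_2&=\delta(y)\,\Gamma_{jpq}^{jk}\,dy^{pq}_k, &
 \Psi_3&=\delta(y)\,\Gamma_{jpq}^{pq}\,d\eta^j .
\end{align*}
The symbols $\delta(y)$ and $V_j\delta(y)$ are divisible by
$\Delta^2$. The functions $y$ and $\Gamma$ have at most simple poles
along $\Delta=0$, and so does $dy$ modulo $u$. Since $u$ annihilates
$\delta(y)$, all four sections are regular.

To compare them for $f$ and $\tilde f$, set
\[ I_1=\Phi_{j,pq}^{jk}y^{pq}_k,\quad I_2=\Phi_{p,qj}^{jk}y^{pq}_k,\quad
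   I_3=\Phi_{j,pq}^{pq}\eta^j,\quad I_4=\Phi_{p,qj}^{pq}\eta^j . \]
Note that $I_3=\tr(m_0^{-1}m_j)\,\eta^j=(a_j/a_0)\,\eta^j$. From
\eqref{eq:trans} we get
\begin{gather*}
 \tilde\Delta=a_0\Delta\,\bigl(1+2I_1+O(y^2)\bigr),\qquad
 \tilde\Gamma_{jpq}=\Gamma_{jpq}+\Phi_{j,pq}+\Phi_{p,qj}+\Phi_{q,jp}+O(y),\\
 \tilde y=y+\chi+O(y^3),\qquad\text{where}\quad
 \chi^{rs}_l=-2\,y^{jk}_l\,y^{pq}_k\,\Phi_{j,pq}^{rs}.
\end{gather*}
The first line gives
\begin{align*}
 \tilde\Psi_0-\Psi_0&=\delta(y)\,(\dlog a_0+2\,dI_1),\\
 \tilde\Psi_2-\Psi_2&=\delta(y)\,d(I_1+2I_2),\\
 \tilde\Psi_3-\Psi_3&=\delta(y)\,d(I_3+2I_4).
\end{align*}
For $\Psi_1$, regard $\chi$ as a quadratic vector field in $y$; only
the values of $\Phi$ on $C$ will matter. The transformation law for
residue symbols gives
$(V_j\delta)(\tilde y)=V_j\delta(y)+V_j(\Div\chi)\,\delta(y)$. Also
$V_j\delta(y)\,de=-\delta(y)\,d(V_je)$ for any $e$ quadratic in $y$.
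Hence
\[ \tilde\Psi_1-\Psi_1
   =\delta(y)\,d\bigl(\eta^jV_j(\Div\chi)-V_j\chi^{jk}_k\bigr). \]
Differentiating the two factors $y$ in $\chi$ in turn, one finds
\[ \Div\chi=-4I_1-2I_3,\qquad V_j\chi^{jk}_k=-2I_1-2I_2 . \]
Since $\eta^jV_jI_1=I_4$ and $\eta^jV_jI_3=\frac32I_3$, we obtain
\[ \tilde\Psi_1-\Psi_1=\delta(y)\,d(2I_1+2I_2-3I_3-4I_4). \]
The coboundary of $\Psi_0-2\Psi_1+2\Psi_2-4\Psi_3$ is therefore
$\delta(y)(\dlog a_0+2\,dI_3)$, which is \eqref{eq:cobound}.
\end{proof}

\subsection{Normal bundles in the tenfold}
From now on $X$ is the variety of \S\ref{ss:tenfold}. We need three
known results.
\begin{enumerate}
\item[(i)] In a simple abelian variety $A$, two subvarieties meet if
their dimensions add up to at least $\dim A$, and every non-singular
subvariety has ample normal bundle (\cite[\S4]{Ha}, \cite{De}).
\item[(ii)] If $Y\subset A$ is non-singular and connected, with ample
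normal bundle, then $H^j(A,\Q)\to H^j(Y,\Q)$ is bijective for
$j\le2\dim Y-\dim A$ (\cite{So}; see also \cite{De}).
\item[(iii)] If $W$ is non-singular and quasi-projective of pure
dimension, and $Y$ is a general hyperplane section, then
$H^j(W,\Q)\to H^j(Y,\Q)$ is bijective for $j<\dim Y$ \cite[II.1.2]{GM}.
\end{enumerate}

\begin{lemma}\label{lem:barth}
Let $Z\subset X$ be a non-singular subvariety of codimension three,
not contained in $E$, with normal bundle $N$. Then $H^1(Z,\cO_Z)=0$,
and
\[ c_1(N)=\theta'|_Z+[D]\quad\text{in }H^2(Z,\Q), \]
where $D$ is a $\Q$-divisor supported on $Z\cap E$, and
$\theta'=\lambda\theta_1+\mu\theta_2$ is a rational class with
$\lambda$ and $\mu$ real and non-zero.
\end{lemma}

\begin{proof}
Let $Z^\circ=Z\cap X^\circ$, and let $W$ be its inverse image in
$A^\circ$. A general hyperplane section of $A$ misses the finite set
$A\smallsetminus A^\circ$. It therefore cuts $W$ in a non-singular
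projective scheme $Y$ of pure dimension $6$, which is connected by
(i). By (ii) and (iii), $H^j(A,\Q)\to H^j(W,\Q)$ is bijective for
$j\le 2$. Taking invariants, we get $H^1(Z^\circ,\Q)=0$ and
$H^2(Z^\circ,\Q)=H^2(A,\Q)^G$. The first equality implies
$H^1(Z,\cO_Z)=0$.

By the second, $c_1(N)$ agrees on $Z^\circ$ with a class
$\theta'\in H^2(A,\Q)^G$. On $Z$ their difference is the class of a
$\Q$-divisor supported on $Z\cap E$. The pullback of $N$ to $Y$ is a
quotient of the normal bundle of $Y$ in $A$, so $\theta'|_Y$ is ample.
By (ii), $\theta'$ is a non-zero Hodge class. It is thus of the form
$\lambda\theta_1+\mu\theta_2$, with $\lambda$ and $\mu$ conjugate
non-zero elements of $F$.
\end{proof}

Now let $B$ be a non-singular projective surface, and let $\cZ$ be any
cycle of codimension three on $X\times B$. Let $\cZ_A=p_*q^*\cZ$ be
the corresponding cycle class on $A\times B$. Its cohomology class is
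$G$-invariant, as one sees by restricting to $A^\circ\times B$. Denote
by
\[ \beta(\cZ)\in H^{1,3}(A)^G\otimes H^{2,0}(B) \]
the indicated K\"unneth component of this class. In local coordinates
on $B$ it is a holomorphic function $\beta(t)$ with values in
$H^{1,3}(A)^G$. It is additive in $\cZ$, and it vanishes if $\cZ$ is
supported on $E\times B$ or over a proper closed subset of $B$.

\begin{lemma}\label{lem:cubic}
Suppose that $\cZ$ is a subvariety whose general fiber over $B$ is
non-singular and connected. Then there are non-zero real numbers
$\lambda$ and $\mu$ such that
\[ (\lambda\theta_1+\mu\theta_2)\cdot\beta(t)^3=0
   \quad\text{in } H^{4,10}(A),\quad\text{for all } t\in B. \]
\end{lemma}

\begin{proof}
We may assume that $\cZ\not\subset E\times B$. We may also replace $B$
by a connected surface \'etale over it. So we can suppose that $\cZ$
is smooth over $B$, and that the divisorial components of
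$\cZ\cap(E\times B)$ have integral fibers, which are all the
divisorial components of $Z\cap E$ in each fiber $Z$. Apply
Lemma~\ref{lem:barth} to one fiber, and extend $D$ to a $\Q$-divisor
$\mathcal D$ on $\cZ$ supported on $E\times B$. Since
$H^1(Z,\cO_Z)=0$, a line bundle on $\cZ$ whose class vanishes in
$H^2(Z,\Q)$ has a power that is trivial on $Z$, and then on a
neighborhood of $Z$. After shrinking $B$ we have
$\det N=\theta'+\mathcal D$ in $\Pic(\cZ)\otimes\Q$.

Take any point of $B$ as the origin, and let $\varphi\in H^{6,0}(A)^G$.
On $X$ the form $\varphi$ restricts to zero on every non-singular
projective variety mapping to $E$, because $E$ has finite image in
$A/G$. Multiply the equations of Lemma~\ref{lem:identity} by $\varphi$
and integrate. The terms containing $\mathcal D$ drop out, and we get
\[ 3\int_X\varphi\,\theta'\,b^3=3\int_X\varphi\,b^2b'
   =4\int_Z\varphi\,w\,\theta'=4\int_X\varphi\,\theta'\,b^3 . \]
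So this integral is zero. The classes $b$ and $\beta$ agree on
$X^\circ$, and the class of $\varphi$ comes from $H^6_c(X^\circ)$.
Hence $\varphi\,b=\varphi\,\beta$, and
$\int_A\varphi\,\theta'\beta^3=0$. The lemma follows from Poincar\'e
duality, as $\theta'\beta^3$ is $G$-invariant.
\end{proof}

\subsection{Hodge theory}
Let $\cZ$ again be any cycle of codimension three on $X\times B$, with
$B$ a non-singular projective surface. Products of forms on $B$ are
taken pointwise, as sections of powers of the canonical bundle $K_B$.

\begin{lemma}\label{lem:hodge}
One has
\[ \beta(\cZ)=\theta_1P+\theta_2Q+\theta_1R+\theta_2S \]
for unique $P,Q\in T_1^{0,2}\otimes H^{2,0}(B)$ and
$R,S\in T_2^{0,2}\otimes H^{2,0}(B)$. Suppose that $Q\ne0$. Then:
\begin{enumerate}
\item if $Q=\sigma P$ for a constant $\sigma$, then $\sigma$ is real;
\item $Q(t)^2$ and $R(t)^2$ are non-zero in $H^{0,4}(A)$ for general
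$t\in B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $H^4(A,\C)^G$ is the direct sum of
\[ \Lambda^2U_i\otimes\Lambda^2U_i'\ \ (i=1,2),\quad
   \End(U_1)\otimes\End(U_2),\quad
   \Lambda^2U_1\otimes\Lambda^2U_2,\quad
   \Lambda^2U_1'\otimes\Lambda^2U_2' . \]
Under $\SL(U_1)\times\SL(U_2)$ it splits into the three lines
$\C\theta_i\theta_j$, the four spaces $\theta_iT_j$, and five further
irreducible representations. These five are the primitive parts of the
$\Lambda^2U_i\otimes\Lambda^2U_i'$, the product $T_1\otimes T_2$, and
the last two summands. Each of the five occurs once, and each has a
non-zero $(0,4)$-part, because all Hodge numbers of the $U_i$ and
$U_i'$ are at least two.

The class of $\cZ_A$ defines a morphism of Hodge structures
$H^2(B,\Q)(-1)\to H^4(A,\Q)^G$. Its image is stable under the Hodge
group and has no $(0,4)$-part, so it lies in the sum of the
$\C\theta_i\theta_j$ and the $\theta_iT_j$. This gives the expression
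for $\beta$.

The maps $T_1\oplus T_2\to H^4(A,\C)$ that send $\tau_1+\tau_2$ to
$\theta_1\tau_1+\theta_2\tau_2$ and to $\theta_2\tau_1+\theta_1\tau_2$
are defined over $\Q$. Hence $P+S$ and $Q+R$ are components of
rational Hodge classes $\zeta_P+\zeta_S$ and $\zeta_Q+\zeta_R$ in
$T\otimes H^2(B,\Q)$. Here $\zeta_P,\zeta_Q\in T_1\otimes H^2(B)$ are
defined over $F$, and $\zeta_S,\zeta_R$ are their conjugates. All four
are invariant under the Hodge group of $A\times B$, which maps onto
that of $A$. Since $T_i$ is irreducible, a non-zero invariant element
of $T_i\otimes H^2(B,\C)$ defines a surjection $H^2(B,\C)\to T_i$, so
it has a non-zero component in $T_i^{0,2}\otimes H^{2,0}(B)$. In
particular $Q\ne0$ implies $R\ne0$. Likewise $Q=\sigma P$ implies
$\zeta_Q=\sigma\zeta_P$, and (1) follows because both classes are real.

For (2) we use the relation between infinitesimal variations of Hodge
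structure and quadrics containing the canonical image
(cf.\ \cite{CGGH}). By symmetry it suffices to treat $Q$. Identify
$T_1$ with its dual by the trace form. Then $\zeta_Q$ becomes an
injective map $\psi:T_1\to H^2(B,\C)$ preserving Hodge types, and by
invariance
\[ \int_B\psi(\alpha)\wedge\psi(\alpha')=\nu\,\tr(\alpha\alpha') \]
for a constant $\nu$. The image of $\psi$ contains a non-zero
holomorphic $2$-form together with its conjugate, so $\nu\ne0$.

Choose bases $e_1,e_2,\dots$ of $U_1^{1,0}$ and $e_1',e_2',\dots$ of
$U_1^{0,1}$. Let $\alpha_{jk}\in T_1^{2,0}=\Hom(U_1^{0,1},U_1^{1,0})$
be the matrix unit taking $e_k'$ to $e_j$. The entries of $Q$ are the
forms $\psi(\alpha_{jk})$, and those of $Q^2$ are non-zero multiples
of the $2\times2$ minors of this matrix. If $Q^2=0$, then
\begin{equation}\label{eq:quadric}
 \psi(\alpha_{11})\psi(\alpha_{22})=\psi(\alpha_{12})\psi(\alpha_{21})
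 \quad\text{in } H^0(B,K_B^{\otimes2}).
\end{equation}

The moduli point of $A$ is generic over $\overline\Q$. So the triple
$(A,B,\cZ_A)$ is a fiber of a family over a variety $\cS'$ that is
smooth over $\cS$, and $\psi$ extends near this fiber to a flat map
preserving Hodge types. Let $\xi\in\Hom(U_1^{1,0},U_1^{0,1})$ send
$e_1$ to $e_1'$, $e_2$ to $e_2'$, and any other basis vector to zero.
Regard $\xi$ as a tangent vector to $\cS$, lift it to $\cS'$, and let
$\kappa\in H^1(B,T_B)$ be the resulting Kodaira--Spencer class. By
Griffiths' description of the Gauss--Manin connection, $\psi$ carries
the action of $\xi$ on $T_1$, which is the commutator with $\xi$, to
cup product with $\kappa$. For $\alpha,\alpha'\in T_1^{2,0}$ this gives
\[ \int_B\bigl(\kappa\cdot\kappa\cdot\psi(\alpha)\bigr)\wedge\psi(\alpha')
   =\nu\,\tr\bigl([\xi,[\xi,\alpha]]\,\alpha'\bigr)
   =-2\nu\,\tr(\xi\alpha\xi\alpha'). \]
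The left side is the pairing of a fixed class in $H^2(B,K_B^{-1})$
with the product $\psi(\alpha)\psi(\alpha')\in H^0(B,K_B^{\otimes2})$.
The right side is $0$ for the pair $(\alpha_{11},\alpha_{22})$, and it
is $-2\nu$ for the pair $(\alpha_{12},\alpha_{21})$. This contradicts
\eqref{eq:quadric}.
\end{proof}

\subsection{Proof of part (b)}
We first show that $Q=0$ for every subvariety $\cZ$ as in
Lemma~\ref{lem:cubic}. Suppose that $Q\ne0$, and evaluate everything
at a general point of $B$.

The ring $H^*(A,\C)$ is the tensor product of the exterior algebras on
$U_1\oplus U_1'$ and $U_2\oplus U_2'$. Each factor is bigraded like
the cohomology of a torus of dimension five, with K\"ahler class
$\theta_i$. Expand $(\lambda\theta_1+\mu\theta_2)\beta^3$. Its
component of bidegree $(1,5)$ in the first factor and $(3,5)$ in the
second is
\[ 3\,\theta_1\theta_2^3\,
   \bigl(Q^2\otimes(\lambda S+\mu R)+2\mu\,PQ\otimes S\bigr), \]
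and there is a symmetric component with the factors exchanged. By
Lemma~\ref{lem:cubic} and hard Lefschetz in each factor,
\begin{equation}\label{eq:two}
\begin{aligned}
 Q^2\otimes(\lambda S+\mu R)+2\mu\,PQ\otimes S&=0,\\
 (\mu P+\lambda Q)\otimes R^2+2\lambda\,P\otimes RS&=0 .
\end{aligned}
\end{equation}
We have $Q^2\ne0$ and $R^2\ne0$ by Lemma~\ref{lem:hodge}(2). The first
equation therefore shows that $R$ is a multiple of $S$, and the second
that $Q$ is a multiple of $P$. Write $\lambda Q=x\,\mu P$ and
$\mu R=x'\lambda S$, with $x$ and $x'$ non-zero. Then \eqref{eq:two}
becomes
\[ x(1+x')+2=0,\qquad x'(1+x)+2=0 . \]
Hence $x=x'$ and $x^2+x+2=0$. So $x$ does not depend on the point of
$B$, and it is not real. This contradicts Lemma~\ref{lem:hodge}(1),
and proves that $Q=0$.

Next consider the cycles \eqref{eq:zt}. The tangent space of
$\Pic^0(A)$ is $H^{0,1}(A)$. Choose non-zero vectors $v\in U_1^{0,1}$
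and $v'\in(U_1')^{0,1}$, and a map $B_0\to\Pic^0(A)$ from a
non-singular projective surface whose tangent plane at some point maps
onto the span of $v$ and $v'$. The Poincar\'e bundle gives a cycle
$\cZ_0$ on $X\times B_0$ with fibers $z_t$. The class $(\cZ_0)_A$ is
the sum of the $G$-translates of $\theta$ times the square of the
Poincar\'e class. Since $v\wedge v'$ is $G$-invariant, the value of
$\beta(\cZ_0)$ at the chosen point is a non-zero multiple of
$(\theta_1+\theta_2)\,v\wedge v'$. Thus $Q\ne0$ for $\cZ_0$.

Let $k\subset\C$ be a countable algebraically closed field over which
$X$, $B_0$, and $\cZ_0$ are defined. Let $t\in B_0(\C)$ be generic
over $k$, and suppose that $z_t$ is rationally smoothable. The
subvarieties and the rational equivalence expressing this are defined
over a finitely generated extension of $k(B_0)$. Spread them out, and
restrict to a surface dominating $B_0$. We obtain a non-singular
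projective surface $B$ with a generically finite map $\pi:B\to B_0$,
subvarieties $\cZ_1,\dots,\cZ_r$ of $X\times B$ with non-singular
connected general fibers, and integers $m\ne0$ and $m_i$, such that
\[ m\,\pi^*\cZ_0-\sum_{i=1}^r m_i\,\cZ_i \]
is rationally equivalent to a cycle supported over a proper closed
subset of $B$. The invariant $Q$ vanishes for such a cycle and for
$\cZ_1,\dots,\cZ_r$. It therefore vanishes for $\pi^*\cZ_0$. This is a
contradiction, since $\pi^*$ is injective on holomorphic $2$-forms.

This proves (b) for $n=10$. For larger $n$, pull $z_t$ back to
$X\times\mathbb P^{n-10}$. A non-singular subvariety of this product
meets a general fiber $X\times\{\mathrm{pt}\}$ transversally, so the
pullback is not rationally smoothable either. \qed

\section{On the identity of Lemma~\ref{lem:identity}}\label{sec:ten}

The proof depends on the two coefficients in Lemma~\ref{lem:identity}
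being different, so an independent check is worth recording. Let $\cZ$
be the intersection of three divisors, with classes
$D_a+\ell_{a1}\,dt_1+\ell_{a2}\,dt_2$ for $a=1,2,3$, where
$D_a\in H^1(X,\Omega^1_X)$ and $\ell_{aj}\in H^1(X,\cO_X)$. Let
$e_{aa'}\in H^2(X,\cO_X)$ be the coefficient of $dt_1\wedge dt_2$ in
the product of the classes with indices $a$ and $a'$. A monomial in
the $e_{aa'}$ vanishes if an index occurs three times, and
$e_{11}e_{23}^2=-2\,e_{12}e_{23}e_{31}$. Here
$b=D_1e_{23}+D_2e_{31}+D_3e_{12}$. With $L=D_1+D_2+D_3$ and
$\Pi=D_1D_2D_3\,e_{12}e_{23}e_{31}$, one finds
\[ b^3=6\,\Pi,\qquad b^2b'=8\,L\,\Pi . \]
This agrees with the lemma, for $w=6\,e_{12}e_{23}e_{31}$.

Three questions are left open. The cycles in part (b) are
homologically trivial, so the theorem does not decide whether nine is
also the bound for rational homology classes. We do not know whether
the factor $2$ in part (a) can be removed for $7\le n\le9$. Finally,
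we have not determined the exact range for any codimension $c\ge4$;
the first case beyond \eqref{eq:kleiman} is that of cycles of
codimension four on tenfolds.

\end{document}
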